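# Resonances determine a radial potential in odd dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ be odd. We prove that a bounded, compactly supported, possibly complex radial potential on $\mathbb R^d$ is determined among such potentials by its resonances, counted with multiplicity. No angular momentum labels are given, and no smoothness or sign condition is imposed. Any positive proportion of the resonances in an arbitrarily thin sector of the lower half-plane already determines the potential. We also prove that the resonances of every nonzero potential in this class obey a Weyl law of the maximal order $R^d$.

## 1. Introduction

Let $d\geq 3$ be odd and $V\in L^\infty_c(\mathbb R^d;\mathbb C)$. The resolvent $(-\Delta+V-z^2)^{-1}:L^2_c\to L^2_{\rm loc}$ continues meromorphically from $\operatorname{Im}z\gg1$ to $\mathbb C$. Its poles are the resonances. Write $m_V(z)$ for their multiplicities, and put $n_V(R)=\sum_{|z|\le R}m_V(z)$.

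### Previous results

**The inverse problem.** On the half-line, the resonances (including eigenvalues) determine a compactly supported potential; see Korotyaev [16], and also [2, 26]. Marletta, Shterenberg and Weikard [18] proved uniqueness for complex potentials and conditional stability for finite data. Further stability results are in [12, 21].

A principal motivation for the half-line problem, stated in [18], is scattering by a radial potential in $\mathbb R^3$. The half-line theorems do not solve that problem. The resonances in $\mathbb R^3$ are the superposition of those of infinitely many half-line operators, one for each angular momentum, and the data do not say which resonance belongs to which operator.

In dimension $d\ge3$, the zero potential is determined by its resonances among real potentials (see Smith and Zworski [22]), but not among complex ones (Christiansen [4]). Isoresonant sets of smooth real potentials supported in a fixed ball of $\mathbb R^3$ are compact (Hislop and Wolf [13]). Datchev and Hezari [7] determine a smooth monotone radial potential, even among nonradial ones, from the resonances of $-h^2\Delta+V$ for a whole sequence $h\to0$. To our knowledge, uniqueness from the resonances of a single operator was not known for radial potentials.

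**Counting.** Zworski proved that $n_V(R)=O(R^d)$ [25]. He also obtained asymptotics of order $R^d$ for radial potentials that are $C^2$ on a closed ball and jump to zero at its boundary [24]. Stefanov [23] identified the constant and showed that it gives a general upper bound for the integrated counting function; Dinh and Vu [8] refined these results. Maximal growth is known for generic potentials [3, 5, 8], most recently by Cunningham [6].

Whether $n_V(R)\ge cR^d$ for every nonzero real $V$ and large $R$ is a well-known open problem [27]. For general nonzero real $V\in C_c^\infty$, the known bound is $\limsup n_V(R)/R>0$, due to Sá Barreto [20].

### New results

Let $\mathcal V$ be the set of radial functions in $L_c^\infty(\mathbb R^d;\mathbb C)$. For $V\in\mathcal V$, let $a=a(V)$ be the radius of the smallest ball centred at $0$ that contains its essential support.

**Theorem 1 (uniqueness).** *If $V,\tilde V\in\mathcal V$ have the same nonzero resonances with the same multiplicities, then $V=\tilde V$ almost everywhere.*

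This follows from a stronger statement. Fix a sector $\Gamma=\{\theta_1\le\arg z\le\theta_2\}$ with $-\pi<\theta_1<\theta_2<0$, and let $\Gamma_R=\Gamma\cap\{0<|z|\le R\}$. The next theorem counts distinct points.

**Theorem 2 (a positive proportion suffices).** *There is a constant $\gamma_\Gamma>0$ such that, for all $V,\tilde V\in\mathcal V$:*

(a) $\#\{z\in\Gamma_R:m_V(z)>0\}=\gamma_\Gamma\,a(V)^2R^2+o(R^2)$;

(b) *if $V\ne\tilde V$, then* $\#\{z\in\Gamma_R:m_V(z)=m_{\tilde V}(z)>0\}=o(R^2)$.

**Theorem 3 (Weyl law).** *Every $V\in\mathcal V$ satisfies $n_V(R)=c_d\,a(V)^dR^d+o(R^d)$, where*
$$c_d=\frac{2d}{\pi(d-2)!}\int_{\operatorname{Re}t>0}\frac{[\operatorname{Re}\eta(t)]_+}{|t|^{d+2}}\,dA(t)>0,\qquad \eta(t)=\sqrt{1+t^2}+\log\frac{t}{1+\sqrt{1+t^2}}.$$

This is the constant of [23]. Theorem 3 settles the lower bound problem for all radial potentials, including smooth and sign-changing ones.

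We also obtain the $d$-dimensional analogue of the conditional stability in [18]. Say that two resonance sets, repeated according to multiplicity, are *$\varepsilon$-close in $|z|<R$* if there is a partial one-to-one pairing between them that includes all their points in $|z|<R$ and pairs only points at distance at most $\varepsilon$.

**Corollary 4 (finite data).** *Given $a_0,M,\delta>0$, there are $R,\varepsilon>0$ with the following property. If $V,\tilde V\in\mathcal V$ are supported in $|x|\le a_0$, are bounded by $M$, and have resonances that are $\varepsilon$-close in $|z|<R$, then*
$$\sup_{0\le r\le a_0}\Big|\int_r^{a_0}(V-\tilde V)(\rho)\,d\rho\Big|<\delta .$$

The competing potential is assumed radial throughout, and multiplicities are part of the data. Corollary 4 gives no rate.

### Outline

A resonance that is simple in one angular momentum and belongs to no other reveals that angular momentum through its multiplicity. The main task is to show that almost all resonances in $\Gamma$ are of this kind. For a general bounded potential there are no asymptotic formulas for individual resonances.

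Instead we complexify the angular momentum, following Regge, and obtain plurisubharmonic functions of angular momentum and frequency (§3). Plurisubharmonicity was introduced into resonance counting by Christiansen [3], with a parameter of the potential as the second variable. Our functions converge in $L^1_{\rm loc}$, which gives the Weyl law (§4). To separate angular momenta we need much finer information, along a rough surface of real codimension two. This comes from a gradient estimate for plurisubharmonic functions on Lipschitz surfaces (§5), which we apply in §6.

## 2. Preliminaries

Write $\mathbb H=\{\operatorname{Re}t>0\}$, and abbreviate "plurisubharmonic" to "psh". The real parameter $\lambda$ tends to $+\infty$.

### Subharmonic functions

We use the following compactness theorem [15, Theorem 4.1.9]. Let $u_n$ be subharmonic on a connected open set and locally uniformly bounded above. Then either $u_n\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $u$. Along that subsequence, $\limsup\sup_Ku_n\le\sup_Ku$ for compact $K$. Together with the maximum principle, this gives:

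**(P)** *If $u_n\le o(1)$ locally uniformly and $\sup_Ku_n\to0$ for one compact set $K$, then $u_n\to0$ in $L^1_{\rm loc}$.*

If $G_\lambda$ is holomorphic in one variable, $\frac1{2\pi}\Delta\log|G_\lambda|$ counts its zeros. So $G_\lambda$ has $O(\lambda)$ zeros in each compact set when $\lambda^{-1}\log|G_\lambda|$ is bounded in $L^1_{\rm loc}$. It has $o(\lambda)$ zeros there when this function tends to $0$ in $L^1_{\rm loc}$.

### Jost functions

Let $\mathcal L=\{l+\frac{d-2}2:l=0,1,\dots\}$. For $\nu=l+\frac{d-2}2$, let $M_\nu$ be the dimension of the space of spherical harmonics of degree $l$. It is strictly increasing in $\nu$, and $M_\nu\sim2\nu^{d-2}/(d-2)!$.

The radial equation is
$$y''=\Big(\frac{\nu^2-1/4}{r^2}+V(r)-z^2\Big)y.\tag{1}$$
Let $\varphi_\nu$ be its solution with $\varphi_\nu\sim r^{\nu+1/2}$ as $r\to0$. It is even and entire in $z$. Let $\psi_\nu$ be the solution that agrees for $r\ge a$ with the free outgoing solution
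$$\psi^0_\nu(r,z)=r^{1/2-\nu}e^{izr}\sum_{j=0}^{n}\frac{(-izr)^j}{j!}\prod_{q=0}^{j-1}\frac{2n-2q}{2n-q},\qquad n=\nu-\tfrac12.$$
With $C_{\nu,k}=2(k/2)^\nu/\Gamma(\nu)$ and $\epsilon_\nu=(-1)^n$, we have [19, §§10.34, 10.49]
$$\psi^0_\nu(r,ik)=C_{\nu,k}\sqrt r\,K_\nu(kr),\qquad \psi^0_\nu(r,-ik)=C_{\nu,k}\sqrt r\,\big(K_\nu(kr)+\epsilon_\nu\pi I_\nu(kr)\big).\tag{2}$$

The Jost function is the entire function
$$F_\nu(z)=\frac{\psi_\nu\varphi_\nu'-\psi_\nu'\varphi_\nu}{2\nu}=1+\frac1{2\nu}\int_0^a\psi^0_\nu V\varphi_\nu\,dr .\tag{3}$$
The radial resolvent has kernel $\varphi_\nu(r_<)\psi_\nu(r_>)/(2\nu F_\nu)$. Separation of variables gives the standard formula (compare [24])
$$m_V(z)=\sum_{\nu\in\mathcal L}M_\nu\operatorname{ord}_zF_\nu,\qquad z\ne0.\tag{4}$$
The finite multiplicity at $z=0$ plays no role. For $V=0$ we have $F_\nu\equiv1$.

**Lemma 5.** *The following hold uniformly in $\nu\in\mathcal L$. The constants depend on $V$ only through upper bounds for $a$ and $\|V\|_\infty$.*

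(a) $|F_\nu(z)-1|\le C\nu^{-1}e^{3a|z|}$.

(b) *For $t$ in a compact subset of $\mathbb H$ and large $\lambda$, we have $F_\nu(i\lambda t)=1+O(1/\lambda)$. Moreover, at $z=\pm i\lambda t$ the function $\varphi_\nu$ has no zeros in $r>0$, and $\operatorname{Re}(\bar t\varphi_\nu'/\varphi_\nu)>0$.*

(c) $F_\nu(z)\ne0$ *if* $\nu\ge C(1+|z|)$.

*Proof.* (a) The function $y=r^{-\nu-1/2}\varphi_\nu$ solves
$$y(r)=1+\int_0^r\frac{\rho\,(1-(\rho/r)^{2\nu})}{2\nu}\,(V(\rho)-z^2)\,y(\rho)\,d\rho.\tag{5}$$
The fraction lies between $0$ and $\rho\log(r/\rho)\le r-\rho$. Hence $|y|\le\cosh\big(r\sqrt{|z|^2+\|V\|_\infty}\big)$. Also $|\psi^0_\nu|\le r^{1/2-\nu}e^{2|z|r}$. Insert these bounds in (3).

(b) Put $k=\lambda t$ and $z=ik$. Integration by parts gives, for large $\lambda$,
$$\begin{aligned}\operatorname{Re}(\bar k\varphi'\bar\varphi)(r)&=\int_0^r\Big[\operatorname{Re}k\,\Big(|\varphi'|^2+\big(\tfrac{\nu^2-1/4}{\rho^2}+|k|^2\big)|\varphi|^2\Big)+\operatorname{Re}(\bar kV)|\varphi|^2\Big]d\rho\\&\ge\tfrac12\operatorname{Re}k\int_0^r\big(|\varphi'|^2+|k|^2|\varphi|^2\big)\,d\rho .\end{aligned}$$
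The last integral is positive and is at least $|k||\varphi(r)|^2$. This proves the claims about $\varphi$. The same identity on $(r,\infty)$ gives $\operatorname{Re}(\bar k\psi'\bar\psi)<0$. Thus
$$|\varphi'/\varphi-\psi'/\psi|\ge\tfrac12\operatorname{Re}k.$$
All this applies to the potentials $\tau V$, $0\le\tau\le1$. The Wronskian identity gives $\partial_\tau F_\nu=(2\nu)^{-1}\int\psi V\varphi\,dr$, so
$$\partial_\tau\log F_\nu=\int_0^a\frac{V\,dr}{\varphi'/\varphi-\psi'/\psi}=O(1/\lambda).$$
Integrate in $\tau$.

(c) For bounded $z$, use (a). If $F_\nu(z)=0$, then $\varphi_\nu=-R_{0,\nu}(z)V\varphi_\nu$, where $R_{0,\nu}$ is the free radial resolvent. For $\operatorname{Im}z\ge0$, its norm on $L^2(0,a)$ is at most $C/|z|$, by the bound for the cut-off free resolvent in $\mathbb R^d$ [10, Theorem 3.1].

By (2), the kernels of $R_{0,\nu}(-ik)$ and $R_{0,\nu}(ik)$ differ by $\pm\pi\sqrt{r\rho}\,I_\nu(kr)I_\nu(k\rho)$. We have $|I_\nu(x)|\le e^{|x|}(e|x|/2\nu)^\nu$, so this difference is $O(e^{-|k|})$ when $\nu\ge C|k|$. Hence $\|R_{0,\nu}(z)V\|<1$ for large $|z|$ and $\nu\ge C|z|$. ∎

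## 3. A two-parameter Borg–Marchenko theorem

We use the scaled variables
$$\nu=\lambda s,\qquad z=-i\lambda t .$$
The lower half-plane in $z$ corresponds to $t\in\mathbb H$. For $b>0$ and $b/2\le r\le b$, put
$$\Omega_b=\{(s,t)\in\mathbb C^2:\operatorname{Re}t>2|\operatorname{Im}s|/b\},\qquad p(r)=\sqrt{t+is/r}\,\sqrt{t-is/r}.$$
The domain $\Omega_b$ is convex and contains $\mathbb R\times\mathbb H$, and $\operatorname{Re}p>0$ on it. Estimates in this section are locally uniform in $(s,t)\in\Omega_b$.

Equation (1) becomes $y''=(\lambda^2p^2+V-\frac1{4r^2})y$. On $[b/2,b]$ it has Liouville–Green solutions
$$y_\pm=p^{-1/2}\exp\Big(\pm\lambda\int_{b/2}^rp\Big)\big(1+O(1/\lambda)\big),\qquad y_\pm'/y_\pm=\pm\lambda p+O(1).$$
Indeed, the leading terms solve the equation exactly with a different bounded potential. Variation of constants, from the left for $y_+$ and from the right for $y_-$, gives Volterra equations for the correction factors with kernels $O(1/\lambda)$. Only boundedness of $V$ is used.

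Suppose that a solution $y=\alpha y_++\beta y_-$ satisfies $|y'/y+\lambda p|\ge c\lambda$ at $r=b/2$. Then $\beta y_-/(\alpha y_+)$ is bounded at $b/2$, and hence is exponentially small at $b$. So $y(b)\neq0$ and
$$\frac{y'}{y}(b)=\frac{y_+'}{y_+}(b)+O(e^{-c'\lambda})=\lambda p(b)+O(1).\tag{6}$$

This applies to the solution with $y(b/2)=1$, $y'(b/2)=0$. It also applies to $\varphi_\nu$ when $\nu=\lambda s\in\mathcal L$. This follows from Lemma 5(b), since $\operatorname{Re}(\bar tp)>0$ for real $s$.

Now let $V\ne\tilde V$, and put $b=a(V-\tilde V)>0$. Let $y,\tilde y$ be the solutions for $V,\tilde V$ with data $(1,0)$ at $b/2$. Define
$$W_\lambda(s,t)=\Big(\frac{y'}y-\frac{\tilde y'}{\tilde y}\Big)(b),\qquad Z_{\lambda,\nu}(t)=\Big(\frac{\varphi_\nu'}{\varphi_\nu}-\frac{\tilde\varphi_\nu'}{\tilde\varphi_\nu}\Big)(b).$$
By (6), on each relatively compact subdomain of $\Omega_b$ the function $W_\lambda$ is holomorphic for large $\lambda$, and
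$$W_\lambda=O(1),\qquad Z_{\lambda,\nu}(t)=W_\lambda(\nu/\lambda,t)+O(e^{-c\lambda}).\tag{7}$$
The purpose of $W_\lambda$ is to put $s=0$ in the interior of the domain. One-dimensional information at $s=0$ then spreads to all angular momenta by the maximum principle.

**Proposition 6.**

(a) $\lambda^{-1}\log|W_\lambda|\to0$ *in* $L^1_{\rm loc}(\Omega_b)$.

(b) *Fix $S>0$. After removing $o(\lambda)$ exceptional values from $\mathcal L\cap[0,S\lambda]$, we have $\lambda^{-1}\log|Z_{\lambda,\nu}|\to0$ in $L^1_{\rm loc}(\mathbb H)$, uniformly over the remaining $\nu$.*

*Proof.* (a) The psh functions $u_\lambda=\lambda^{-1}\log|W_\lambda|$ are at most $o(1)$ locally uniformly. We bound them from below on the line $s=1/(2\lambda)$, where (1) reads $y''=(k^2+V)y$ with $k=\lambda t$.

Put $x=r-b/2$, $L=b/2$ and $q(x)=(V-\tilde V)(r)$. Then
$$E(k):=(y'\tilde y-y\tilde y')(b)=\int_0^Lq\,y\tilde y\,dx .$$
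Transformation operators [17, Chapter 1] give $y=\cosh kx+\int_0^xA(x,\xi)\cosh k\xi\,d\xi$, with $A$ bounded and independent of $k$, and likewise for $\tilde y$. Multiplying, as in [14], we obtain
$$2y\tilde y=1+\cosh2kx+\int_0^xB(x,\xi)\cosh2k\xi\,d\xi$$
with $B$ bounded. Therefore
$$2E(k)=\int_0^Lq\,dx+\int_0^Lq_1(\xi)\cosh2k\xi\,d\xi,\qquad q_1(\xi)=q(\xi)+\int_\xi^LB(x,\xi)q(x)\,dx .$$
If $q_1$ vanished near $L$, so would $q$, by Gronwall's inequality. This would contradict the definition of $b$.

So $E$ is the Laplace transform of a finite measure whose support has convex hull $[-2L,2L]$. By the Paley–Wiener and Ahlfors–Heins theorems [15, §§16.1, 16.3], such a transform satisfies
$$\lambda^{-1}\log|E(\lambda t)|\to2L\operatorname{Re}t\quad\text{in }L^1_{\rm loc}(\mathbb H).$$
Since $y(b)\tilde y(b)=(\frac14+o(1))e^{2L\lambda t}$, we get $u_\lambda(1/(2\lambda),\cdot)\to0$ in $L^1_{\rm loc}(\mathbb H)$. Hence $\sup_Ku_\lambda\to0$ for $K=[0,1]\times\{|t-2|\le1\}$. Now apply (P).

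(b) Choose a closed disc $D\subset\mathbb H$ with $\{|s|\le3S\}\times D\subset\Omega_b$. By (a) and Fubini's theorem, there are $t_\lambda\in D$ such that $u_\lambda(\cdot,t_\lambda)\to0$ in $L^1(|s|<3S)$. So $W_\lambda(\cdot,t_\lambda)$ has $o(\lambda)$ zeros $s_j$ in $|s|<2S$. The function
$$u_\lambda(s,t_\lambda)-\lambda^{-1}\sum_j\log|s-s_j|$$
is harmonic in that disc and tends to $0$ in $L^1$. It therefore tends to $0$ uniformly on $[0,S]$.

Discard the $o(\lambda)$ points of $\lambda^{-1}\mathcal L\cap[0,S]$ that lie within $1/\lambda$ of some $s_j$. For each $j$, the sum of $|\log|s-s_j||$ over the remaining points $s$ is $O(\lambda)$. Thus $\sum_s|u_\lambda(s,t_\lambda)|=o(\lambda)$.

After discarding $o(\lambda)$ more points, $u_\lambda(s,t_\lambda)\to0$ uniformly. By (7), $\lambda^{-1}\log|Z_{\lambda,\nu}(t_\lambda)|\to0$ uniformly for the remaining $\nu$. Apply (P) in $\mathbb H$ along an arbitrary sequence of such pairs $(\lambda,\nu)$. ∎

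## 4. The limiting distribution and the Weyl law

Let $V\neq0$. For $s\ge0$ and $t\in\mathbb H$, put
$$\Phi(s,t)=2\sqrt{s^2+a^2t^2}+2s\log\frac{at}{s+\sqrt{s^2+a^2t^2}} .$$
For $s>0$ we have $\Phi=2s\,\eta(at/s)$ and
$$\partial_t\Phi=\frac{2\sqrt{s^2+a^2t^2}}t\ne0,\qquad \partial_s\operatorname{Re}\Phi=\log\left|\frac{\sqrt{s^2+a^2t^2}-s}{\sqrt{s^2+a^2t^2}+s}\right|<0.\tag{8}$$
Also $\operatorname{Re}\Phi(0,t)=2a\operatorname{Re}t>0$, and $\operatorname{Re}\Phi\to-\infty$ as $s\to\infty$. Hence
$$\Sigma=\{(s,t)\in(0,\infty)\times\mathbb H:\operatorname{Re}\Phi=0\}$$
is the graph of a smooth function $s=\sigma(t)$ over $\mathbb H$. The pair $(s,\operatorname{Im}\Phi)$ gives local coordinates on $\Sigma$.

Put $k=\lambda t$. Let $Y,Y_I,Y_K$ be the logarithmic derivatives at $r=a$ of $\varphi_\nu$, $\sqrt rI_\nu(kr)$ and $\sqrt rK_\nu(kr)$. By (2) and (3),
$$F_\nu(-ik)=F_\nu(ik)\,(1+\epsilon_\nu T),\qquad T=\frac{\pi I_\nu(ka)}{K_\nu(ka)}\,\frac{Y-Y_I}{Y-Y_K}.\tag{9}$$

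Uniformly for $\nu=\lambda s\in\mathcal L$ with $s$ bounded and $t$ in a compact subset of $\mathbb H$,
$$\pi I_\nu(ka)/K_\nu(ka)=(1+o(1))e^{\lambda\Phi},\qquad Y_K=-(1+o(1))\lambda p(a).$$
For $\nu\to\infty$ these follow from Debye's expansions, which are uniform in closed subsectors of $\mathbb H$ [19, §10.41]. For bounded $\nu$ they follow from the large-argument expansions [19, §10.40].

Apply §3 to the pair $(V,0)$, so that $b=a$ and $Y-Y_I=Z_{\lambda,\nu}$. We obtain
$$T=(1+o(1))\,e^{\lambda\Phi}\frac{Z_{\lambda,\nu}}{2\lambda p(a)}=(1+o(1))\,e^{\lambda\Phi}\big(G_\lambda+O(e^{-c\lambda})\big),\qquad G_\lambda:=\frac{W_\lambda}{2\lambda p(a)}.\tag{10}$$
Here $G_\lambda$ is holomorphic in $(s,t)$, and $\lambda^{-1}\log|G_\lambda|\to0$ in $L^1_{\rm loc}(\Omega_a)$.

Define measures on $[0,\infty)\times\mathbb C$ by
$$\mu_\lambda=\lambda^{-2}\sum_{\nu\in\mathcal L}\ \sum_{t:\,F_\nu(-i\lambda t)=0}\delta_{(\nu/\lambda,\,t)},$$
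with zeros repeated according to their order. By Lemma 5(c), $\mu_\lambda$ is supported in $s\le C(|t|+1/\lambda)$. Put $U=[\operatorname{Re}\Phi]_+$ for $t\in\mathbb H$, and $U=0$ for $t\notin\mathbb H$.

**Proposition 7.** *The measures $\mu_\lambda$ converge vaguely to $\mu=ds\otimes\frac1{2\pi}\Delta_tU(s,\cdot)$.*

*Proof.* Let $U_{\lambda,\nu}(t)=\lambda^{-1}\log|F_\nu(-i\lambda t)|$. By Lemma 5(a) and (b), these functions are locally uniformly bounded above and tend to $0$ in $\operatorname{Re}t<0$, uniformly in $\nu$. So every sequence of them with $\lambda\to\infty$ is precompact in $L^1_{\rm loc}(\mathbb C)$. In particular,
$$F_\nu(-i\lambda\,\cdot)\text{ has }O(\lambda)\text{ zeros in each compact set, uniformly in }\nu.\tag{11}$$

Take a sequence with $\nu/\lambda\to s$ and $\nu$ nonexceptional in Proposition 6(b). By (10), $\lambda^{-1}\log|T|\to\operatorname{Re}\Phi(s,\cdot)$ locally in measure on $\mathbb H$. This limit is nonzero almost everywhere. So (9) gives $U_{\lambda,\nu}\to U(s,\cdot)$ locally in measure, and precompactness improves this to convergence in $L^1_{\rm loc}(\mathbb C)$.

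For a test function $\chi$,
$$\int\chi\,d\mu_\lambda=\frac1\lambda\sum_\nu\frac1{2\pi}\int U_{\lambda,\nu}(t)\,\Delta_t\chi(\nu/\lambda,t)\,dA(t).$$
The summands are uniformly bounded, so the exceptional $\nu$ contribute $o(1)$. Up to $o(1)$, the sum is therefore a Riemann sum for $\int\chi\,d\mu$. ∎

We record three properties of $\mu$.

* Since $U$ is homogeneous of degree one, $\mu(\rho E)=\rho^2\mu(E)$ for $\rho>0$. In particular, the sets $\{|t|=\text{const}\}$ are null.
* Over $\mathbb H$, the measure $\mu$ is carried by $\Sigma$, where it equals $\frac1{2\pi}|ds\wedge d\operatorname{Im}\Phi|$. Its projection to $\mathbb H$ therefore has a smooth positive density.
* The potential enters $U$ only through the product $at$. So the projection of $\mu$ to the $t$-plane is $a^2$ times a measure independent of $V$.

**Proof of Theorem 3.** We may assume $V\ne0$. By (4), the asymptotics of $M_\nu$ and Proposition 7,
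$$\lambda^{-d}n_V(\lambda)\to\int_{|t|\le1}\frac{2s^{d-2}}{(d-2)!}\,d\mu=\frac1{2\pi}\int_{|t|\le1}\Delta H,\qquad H(t)=\int_0^\infty\frac{2s^{d-2}}{(d-2)!}\,U(s,t)\,ds .$$
The function $H$ is homogeneous of degree $d$, so the limit equals $\frac d{2\pi}\int_{-\pi/2}^{\pi/2}H(e^{i\theta})\,d\theta$. The substitution $\rho=a/s$ gives
$$H(e^{i\theta})=\frac{4a^d}{(d-2)!}\int_0^\infty[\operatorname{Re}\eta(\rho e^{i\theta})]_+\frac{d\rho}{\rho^{d+1}}.$$
The limit is therefore $c_da^d$. ∎

## 5. Plurisubharmonic functions on Lipschitz surfaces

By (9), resonances lie on the set where $s$ is real and $|T|=1$. We need to know that $G_\lambda$ varies slowly near most of this set. Estimates valid outside a set of small volume, such as those of [1], do not suffice, because our set has codimension two and depends on $G_\lambda$.

In this section $w=x+iy\in\mathbb C^2$, with $x,y\in\mathbb R^2$.

**Lemma 8.** *There are absolute constants $C,\delta_0>0$ such that the following holds for $0<\delta<\delta_0$. Let $v$ be psh and $1$-Lipschitz on $\{|w|<20\}$. Let $f:\{|x|<3\}\to\mathbb R^2$ be $\delta$-Lipschitz. Suppose $|v|\le\delta^3$ and $|f|\le\delta^3$. Then, for $0<r<1$,*
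$$\int_{|x|<1}\Big(\operatorname*{avg}_{B(x+if(x),\,r)}|\nabla v|\Big)\,dx\le C\delta .$$

*Proof.* Multiply $f$ by a cutoff equal to $1$ on $|x|\le1$. We may then assume that $f$ is $2\delta$-Lipschitz on $\mathbb R^2$ and supported in $|x|<2$. By mollifying $f$ and $v$, and averaging over translates of $v$, it suffices to prove
$$\int_{|x|<1}|\nabla v(x+if(x))|\,dx\le C\delta\tag{12}$$
for smooth $f$ and for smooth $v$ defined on $|w|<18$.

*Step 1: an almost holomorphic parametrization.* We use an extension of the kind studied by Dyn'kin [11]. Let $f_\tau$ be the mollification of $f$ at scale $\tau$ by a smooth radial kernel supported in the unit disc. Put
$$J(x+iy)=f_{|y|}(x)+i\,(y\cdot\nabla)f_{|y|}(x),\qquad\Psi(w)=w+iJ(w).$$
Then $J$ is $C\delta$-Lipschitz. For small $\delta_0$, the map $\Psi$ is $2$-bi-Lipschitz and sends $\{|w|<4\}$ into $\{|w|<5\}$. Also $\Psi(x)=x+if(x)$. Write $\beta=|\bar\partial\Psi|$.

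For a dyadic square $Q\subset\mathbb R^2$ of side $\ell$, set
$$R_Q=\{x\in Q,\ \ell/2<|y|\le\ell\},\qquad\beta_Q^2=\ell^{-4}\inf_{A\text{ affine}}\int_{3Q}|f-A|^2 .$$
The map $f\mapsto J$ is linear and sends affine functions to holomorphic ones. Subtracting $A$ and putting all derivatives on the mollifier gives $\beta\le C\beta_Q$ on $R_Q$. Dorronsoro's inequality [9] states that
$$\sum_Q\beta_Q^2\,\ell(Q)^2\le C\|\nabla f\|_{L^2}^2 ,$$
and the right side is at most $C\delta^2$.

Since $v$ is subharmonic and $1$-Lipschitz, testing against a cutoff shows that $\Delta v$ has mass $O(\ell^3)$ on any subset of $\{|w|<5\}$ of diameter $O(\ell)$. Summing over the sets $R_Q$, we obtain
$$\int_{|w|<4}\frac{\beta^2}{|y|^2}\le C\delta^2,\qquad\int_{|w|<4}\frac{\beta^2\,(\Delta v)\circ\Psi}{|y|}\le C\delta^2 .\tag{13}$$

Caccioppoli's inequality for the nonnegative subharmonic function $v+\delta^3$ gives $\int_{|w|<5}|\nabla v|^2\le C\delta^6$. Since $|\nabla v|\le1$, the $L^3$ norm of $\nabla v$ there is at most $C\delta^2$. As $1/|y|\in L^{3/2}_{\rm loc}$, Hölder's inequality gives
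$$\int_{|w|<4}\frac{|\nabla v|\circ\Psi}{|y|}\le C\delta^2.\tag{14}$$

*Step 2: restriction to discs.* For a unit vector $e\in\mathbb R^2$ and $\kappa\in[-1,1]$, set
$$w(\zeta)=\kappa e^\perp+\zeta e,\qquad\iota(\zeta)=\Psi(w(\zeta)),\qquad\zeta=\xi+i\tau,\quad|\zeta|<3 .$$
Let $\langle\cdot\rangle$ denote integration over $(e,\kappa)$. Polar coordinates in $y$ give, for $\Theta\ge0$,
$$\Big\langle\int_{|\zeta|<3}\Theta(w(\zeta))\,dA\Big\rangle\le2\int_{|w|<4}\frac\Theta{|y|}.\tag{15}$$

Because the mollifier is even and $f$ is smooth, $f_{|\tau|}$ is a smooth even function of $\tau$. So $\iota$ is smooth, and $\bar\partial\iota=0$ when $\tau=0$. Also $|\bar\partial\iota|\le C\beta(w(\zeta))$. Define
$$g=\sum_jv_{w_j}(\iota)\,\partial\iota_j,\qquad h=\sum_jv_{w_j}(\iota)\,\bar\partial\iota_j .$$
Then $|g|+|h|\le C|\nabla v(\iota)|\le C$ and $|h|\le C\beta$.

In $\bar\partial g-\partial h$, the terms containing $v_{w_jw_k}$ or $\partial\bar\partial\iota$ cancel. What remains is
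$$\bar\partial g-\partial h=P-N,\qquad P=\sum v_{w_j\bar w_k}\partial\iota_j\overline{\partial\iota_k},\qquad N=\sum v_{w_j\bar w_k}\bar\partial\iota_j\overline{\bar\partial\iota_k}.$$
Plurisubharmonicity gives $P\ge0$ and $0\le N\le C\beta^2\,\Delta v(\iota)$.

Fix $\chi\in C_c^\infty(|\zeta|<3)$ with $0\le\chi\le1$ and $\chi=1$ on $|\zeta|\le2$. Put
$$\omega=\bar\partial(\chi g)-\partial(\chi h)=\chi P-\chi N+(g\,\bar\partial\chi-h\,\partial\chi).$$
Since $\int\omega=0$ and $\chi P\ge0$, the $L^1$ norm of $\chi P$ is at most the sum of the $L^1$ norms of the other two terms. Thus (13)–(15) give
$$\big\langle\|\omega\|_{L^1}\big\rangle\le C\delta^2,\qquad\Big\langle\int\frac{|\chi h|^2}{|\tau|}\,dA\Big\rangle\le C\delta^2.\tag{16}$$

*Step 3: restriction to the real axis.* For real $\xi_0\in[-1,1]$, the Cauchy–Pompeiu formula gives
$$g(\xi_0)=\frac1\pi\int\frac{\omega(\zeta)}{\xi_0-\zeta}\,dA-\frac1\pi\int\frac{(\chi h)(\zeta)}{(\xi_0-\zeta)^2}\,dA=:g_1(\xi_0)+g_2(\xi_0).$$
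The second integral converges absolutely, and the integration by parts is valid, because $h=O(|\tau|)$.

As a function of $\xi_0$, the imaginary part of $1/(\pi(\xi_0-\zeta))$ is a Poisson kernel up to sign. The real part is the Hilbert transform of that kernel. So $g_1$ is the sum of a function and the Hilbert transform of a function, both of $L^1(\mathbb R)$ norm at most $\|\omega\|_{L^1}$. Kolmogorov's weak-type inequality gives
$$|\{|g_1|>\alpha\}|\le C\|\omega\|_{L^1}/\alpha .$$

The Fourier transform of $\xi\mapsto(\xi-i\tau)^{-2}$ at frequency $\theta$ is bounded by $C|\theta|e^{-|\tau\theta|}$. The integral $\int|\tau|\theta^2e^{-2|\tau\theta|}d\tau$ does not depend on $\theta\neq0$. By Cauchy–Schwarz in $\tau$ and Plancherel's theorem,
$$\|g_2\|_{L^2(\mathbb R)}^2\le C\int|\chi h|^2\,|\tau|^{-1}\,dA .$$

Since $|g|\le\min(C,|g_1|)+|g_2|$, we conclude that
$$\int_{-1}^1|g|\,d\xi\le2\delta+C\|\omega\|_{L^1}\log(C/\delta)+C\|g_2\|_{L^2}.$$
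By (16), $\big\langle\int_{-1}^1|g|\,d\xi\big\rangle\le C\delta$.

On the real axis, $\partial\iota=e+O(\delta)$. So $g=\sum_je_jv_{w_j}(x+if(x))+O(\delta)$, where $x=\kappa e^\perp+\xi e$. For each $e$, these points $x$ cover the unit disc. Finally, $\int_{S^1}|e_1A_1+e_2A_2|\,de\ge c|A|$ for all $A\in\mathbb C^2$. This proves (12). ∎

**Lemma 9.** *Let $u_\lambda$ be psh on $\{|w|<30\rho\}$, with $u_\lambda\to0$ in $L^1_{\rm loc}$. Fix a small $\delta>0$. For large $\lambda$, and for all $x\in\mathbb R^2$ with $|x|<\rho$ outside a set of measure at most $C\delta\rho^2$, there is a point $w^*$ such that*
$$|\operatorname{Re}w^*-x|\le1/\lambda,\qquad|\operatorname{Im}w_1^*|\le1/\lambda,\qquad|\operatorname{Im}w^*_2+u_\lambda(w^*)|\le2/\lambda,\tag{17}$$
$$u_\lambda(w)\le u_\lambda(w^*)+\delta|w-w^*|\qquad\text{for }|w|\le25\rho.\tag{18}$$
*Moreover, $u_\lambda(w^*)=o(1)$ uniformly in $x$.*

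*Proof.* Define
$$v(w)=\max_{|w'|\le25\rho}\big(u_\lambda(w')-\delta|w-w'|\big).$$
This function is $\delta$-Lipschitz, and $u_\lambda\le v\le o(1)$ on $|w|\le25\rho$. Since $u_\lambda\to0$ in $L^1$ there, $v\to0$ uniformly on that ball. Consequently every maximizer $w'$ lies within $o(1)$ of $w$.

On $|w|<20\rho$ we therefore have $v(w)=\sup_{|h|\le\rho}(u_\lambda(w+h)-\delta|h|)$ for large $\lambda$. A continuous supremum of psh functions is psh, so $v$ is psh there.

For $|x|<3\rho$, the contraction principle gives a unique $f(x)\in[-\rho,\rho]$ with
$$f(x)=-v(x_1,\,x_2+if(x)).$$
The function $f$ is $2\delta$-Lipschitz and is uniformly $o(1)$. Put $w_x=(x_1,x_2+if(x))$. After rescaling by $\rho$, apply Lemma 8, with $2\delta$ in place of $\delta$, to $v/\delta$ and $(0,f)$. This gives
$$\int_{|x|<\rho}\Big(\operatorname*{avg}_{B(w_x,1/\lambda)}|\nabla v|\Big)\,dx\le C\delta^2\rho^2.\tag{19}$$

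Let $w^*$ be a maximizer for $v(w_x)$, and suppose $|w^*-w_x|\ge1/\lambda$. Let $w''$ be the point at distance $1/(2\lambda)$ from $w_x$ on the segment to $w^*$. Then $v(w'')\ge v(w_x)+\delta/(2\lambda)$. The averages of $v$ over the balls of radius $1/(8\lambda)$ about $w''$ and $w_x$ therefore differ by at least $\delta/(4\lambda)$. By Poincaré's inequality, the integrand in (19) is at least $c\delta$. So this case occurs only within a set of $x$ of measure at most $C\delta\rho^2$.

For all other $x$, we have $|w^*-w_x|<1/\lambda$ and $u_\lambda(w^*)=v(w_x)+\delta|w^*-w_x|$. This gives (17) and the last assertion. Finally,
$$u_\lambda(w)\le v(w_x)+\delta|w-w_x|\le u_\lambda(w^*)+\delta|w-w^*|,$$
which is (18). ∎

## 6. Different angular momenta rarely share a resonance

Let $N_\lambda(t)=\sum_\nu\operatorname{ord}_{-i\lambda t}F_\nu$. Thus $N_\lambda(t)=1$ means that exactly one Jost function vanishes at $-i\lambda t$, and that its zero is simple.

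**Proposition 10.** *For $V\ne0$ and every compact $K\subset\mathbb H$,*
$$\sum_{t\in K}\,[N_\lambda(t)-1]_+=o(\lambda^2).$$

*Proof.* It suffices to treat a small disc about each $t_0\in\mathbb H$. Let $s_0=\sigma(t_0)$ and $\Phi_0=\Phi(s_0,t_0)\in i\mathbb R$. The function $\Phi$ extends holomorphically near $(s_0,t_0)$. By (8),
$$w_1=s-s_0,\qquad w_2=i(\Phi(s,t)-\Phi_0)$$
are holomorphic coordinates on a neighbourhood of a closed ball $|w|\le30\rho$. In these coordinates $\Sigma$ is $\mathbb R^2$, and $e^{\lambda\Phi}=e^{\lambda\Phi_0}e^{-i\lambda w_2}$.

Choose a disc $D$ about $t_0$ so small that the part of $\Sigma$ over $D$ corresponds to a smoothly bounded domain $X\Subset\{|x|<\rho\}$. By Proposition 7,
$$\sum_{t\in D}N_\lambda(t)=\Big(\frac{|X|}{2\pi}+o(1)\Big)\lambda^2.\tag{20}$$
We will construct almost this many zeros with distinct values of $t$.

Fix a small $\delta>0$. Below, $c$ and $C$ are independent of $\delta$ and $\lambda$, and $\lambda$ is large depending on $\delta$. Apply Lemma 9 to $u_\lambda=\lambda^{-1}\log|G_\lambda|$. Remove from $X$ the exceptional set of that lemma and the $\delta$-neighbourhood of $\partial X$. The remaining set $X'$ has measure at least $|X|-C\delta$.

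*Construction of zeros.* Let $x\in X'$, and let $w^*$ be the point given by Lemma 9. By (18), $|G_\lambda/G_\lambda(w^*)|\le e$ on the ball of radius $1/(\delta\lambda)$ about $w^*$. Schwarz's lemma gives
$$G_\lambda(w)=G_\lambda(w^*)\,(1+O(\delta))\qquad\text{for }|w-w^*|\le20/\lambda.\tag{21}$$
Since $|G_\lambda(w^*)|=e^{o(\lambda)}$, the error $O(e^{-c\lambda})$ in (10) is $o(|G_\lambda(w^*)|)$.

Choose $s=\nu/\lambda$, with $\nu\in\mathcal L$, such that $|s-s_0-x_1|\le1/(2\lambda)$. On the complex line $w_1=s-s_0$, for $|w_2-w_2^*|\le10/\lambda$, equations (10) and (21) give
$$T=(1+O(\delta))\,A\,e^{-i\lambda(w_2-w_2^*)},\qquad A=e^{\lambda\Phi_0-i\lambda w_2^*}G_\lambda(w^*).$$
By (17), $|\log|A||\le2$. So the equation $Ae^{-i\lambda(w_2-w_2^*)}=-\epsilon_\nu$ has a root with $|\operatorname{Re}w_2-x_2|\le\pi/\lambda$ and $|w_2-w_2^*|\le8/\lambda$.

By Rouché's theorem, $T=-\epsilon_\nu$ has a root within $C\delta/\lambda$ of this one. Call the corresponding point $(s,t)$ *marked*. By (9), $F_\nu(-i\lambda t)=0$. The coordinate $w$ of this point is within $o(1)$ of $x$, so $t\in D$.

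Every $x\in X'$ lies in a rectangle with sides $1/\lambda$ and $(2\pi+C\delta)/\lambda$ centred at $\operatorname{Re}w$ for some marked point. Hence the number of marked points is at least
$$\lambda^2\,\frac{|X|-C\delta}{2\pi+C\delta}.\tag{22}$$

*Distinct marked points have distinct $t$.* Suppose $(s,t)$ and $(s',t)$ are marked, with $j=\lambda(s'-s)\ge1$. Let $w^*$ be the point used to construct $(s,t)$. By (18),
$$|G_\lambda(s',t)|\le e^{C\delta j}|G_\lambda(w^*)|.$$
By (8), $\lambda\operatorname{Re}\big(\Phi(s',t)-\Phi(s,t)\big)\le-cj$. Combining these with (10) and (21),
$$1=\frac{|T(s',t)|}{|T(s,t)|}\le e^{(C\delta-c)j}.$$
This is impossible for small $\delta$.

So (22) is a lower bound for $\#\{t\in D:N_\lambda(t)\ge1\}$. Subtract it from (20), let $\lambda\to\infty$, and then let $\delta\to0$. ∎

## 7. Uniqueness and finite data

**Proof of Theorem 2.** Take $\lambda=R$. Under $z=-i\lambda t$, the set $\Gamma_R$ corresponds to $i\Gamma_1\subset\mathbb H$. By Proposition 7 and the homogeneity of $\mu$, at most $(C\rho^2+o(1))\lambda^2$ distinct resonances have $|t|\le\rho$. It therefore suffices to work on the compact set $K=i\Gamma_1\cap\{|t|\ge\rho\}$ and then let $\rho\to0$.

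(a) The case $V=0$ is trivial. Otherwise, by Proposition 10, the number of distinct resonances over $K$ is $\lambda^2\mu_\lambda(\{t\in K\})+o(\lambda^2)$. Proposition 7 and the three properties of $\mu$ give the claim.

(b) We may assume that both potentials are nonzero. Consider the points $t\in K$ with
$$m_V(-i\lambda t)=m_{\tilde V}(-i\lambda t)>0.$$
By Proposition 10, all but $o(\lambda^2)$ of them satisfy $N_\lambda(t)=\tilde N_\lambda(t)=1$.

At such a point, let $F_\nu$ and $\tilde F_{\tilde\nu}$ be the Jost functions that vanish. Equation (4) gives $M_\nu=M_{\tilde\nu}$, and hence $\nu=\tilde\nu$. By Lemma 5(c), $\nu\le S\lambda$ for a fixed $S$.

Both $\varphi_\nu$ and $\tilde\varphi_\nu$ are then multiples of $\psi^0_\nu$ for large $r$. They solve the same equation for $r>b=a(V-\tilde V)$, so they are proportional there. Thus $Z_{\lambda,\nu}(t)=0$, where $Z$ is now formed from the pair $(V,\tilde V)$.

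By Proposition 6(b), each nonexceptional $\nu\le S\lambda$ accounts for $o(\lambda)$ such points, uniformly in $\nu$. By (11), each of the $o(\lambda)$ exceptional values accounts for $O(\lambda)$ points. The total is $o(\lambda^2)$. ∎

**Proof of Theorem 1.** Suppose $V\ne\tilde V$. One of them, say $V$, is nonzero. If $m_V=m_{\tilde V}$ away from $0$, the sets counted in Theorem 2(a) and 2(b) coincide. This is impossible, because $\gamma_\Gamma a(V)^2>0$. ∎

**Proof of Corollary 4.** Suppose the statement fails. Then there are pairs $V_n,\tilde V_n$ that satisfy the hypotheses with $R=n$ and $\varepsilon=1/n$ but violate the conclusion. Pass to a subsequence along which $V_n\to V$ and $\tilde V_n\to\tilde V$ weak-* in $L^\infty(0,a_0)$.

By (5), the Arzelà–Ascoli theorem and (3), each Jost function converges locally uniformly in $z$ to that of the limit potential. By Lemma 5(c), only a fixed finite set of $\nu$ contributes resonances to any given disc. Hurwitz's theorem and (4) then give $m_V=m_{\tilde V}$ away from $0$.

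By Theorem 1, $V=\tilde V$. Bounded weak-* convergence implies uniform convergence of primitives, so $\int_r^{a_0}(V_n-\tilde V_n)\to0$ uniformly in $r$. This is a contradiction. ∎
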